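# Time reversal of parabolic stochastic PDEs with multiplicative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reverse time in the stochastic heat equation on the circle with noise coefficient $\sigma(u)$. The noise is white in time and has a spatial correlation of Riesz type of order $\alpha\in(0,1]$, where $\alpha=1$ is space-time white noise. For smooth and uniformly positive $\sigma$, we show that the reversed field is a Dirichlet process whose drift contains the renormalized KPZ term $-(\sigma'/\sigma)(u)(\partial_xu)^2$. If $\sigma$ is not constant, the reversed field is a semimartingale if and only if $\alpha<\frac12$. The negative part of this dichotomy extends to degenerate coefficients. In particular, the time reversal of one-dimensional super-Brownian motion is not a semimartingale.

## 1 Introduction

Let $u$ solve
$$\partial_tu_t(x)=\tfrac12\partial_x^2u_t(x)+b(u_t(x))+\sigma(u_t(x))\dot W(t,x),\qquad (t,x)\in(0,T]\times\mathbb T, \tag{1.1}$$
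where $\mathbb T=\mathbb R/\mathbb Z$ and $u_0$ is deterministic and continuous. The Gaussian noise $\dot W$ is white in time. Its spatial correlation behaves like $|x|^{-\alpha}$ if $\alpha\in(0,1)$ and is a Dirac mass if $\alpha=1$.

Our subject is the *reversed field* $\hat u_t:=u_{T-t}$, which is again a Markov process. We ask which equation it solves and whether it is again a diffusion. The latter requires at least that $\langle\hat u_t,\varphi\rangle$ be a semimartingale in the filtration of $\hat u$ for smooth $\varphi$. Reversed equations are needed in the study of entropy production, in entropic optimal transport and in score-based sampling.

A reversed semimartingale need not be a semimartingale [26]. For finite-dimensional diffusions, however, the diffusion property survives under mild conditions; see Föllmer [8], Haussmann and Pardoux [16], Millet, Nualart and Sanz [20], and [1]. The infinite-dimensional problem goes back to Föllmer and Wakolbinger [10] and to [21], who treated countable systems of SDEs.

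For stochastic PDEs, much less is known. Linear equations with additive noise and their Girsanov perturbations are studied in [24, 5], and Dalang and Walsh [4] obtained a negative result for a linear hyperbolic equation. Li, Zhao and Zhu [18] reverse stationary equations with a state-dependent Hilbert–Schmidt noise coefficient under a finite energy hypothesis. In [19], the form of the reversed dynamics is an assumption. The formula for logarithmic derivatives in [22] does not cover space-time white noise on $L^2$, and the reversed drift is not identified there. Finally, reversing the stationary KPZ equation changes the sign of its nonlinearity [13, 14, 6]. This corresponds to $\sigma(u)=u$, $\alpha=1$, and rests on an explicit invariant measure. To our knowledge, both of our questions were open for general $\sigma$.

We show that $\hat u$ satisfies, in a weak sense,
$$\partial_t\hat u=-\frac{\sigma'(\hat u)}{\sigma(\hat u)}\Big((\partial_x\hat u)^2-\infty\cdot\sigma^2(\hat u)\Big)+\sigma(\hat u)\dot{\hat W}+\text{a remainder}, \tag{1.2}$$
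where the remainder includes the Laplacian. After testing against $\varphi$ and integrating in time, the remainder is absolutely continuous if $\alpha<1$ and almost Lipschitz in $L^2$ if $\alpha=1$. We need neither stationarity nor any knowledge of the law of $u_t$. We then show that for nonconstant $\sigma$, the field $\hat u$ is a diffusion exactly when $\alpha<\frac12$.

The threshold has a simple heuristic explanation. Near a point $x$, the size of the small-scale oscillations of $u_t$ is proportional to $\sigma(u_t(x))$. The classical reversal formula differentiates the law of $u_t$ along the vector field $\sigma(u)Q(\sigma(u)\varphi)$, where $Q$ is the covariance operator of the noise. At frequency $N$, this field violates the proportionality by a relative amount $N^{\alpha-1}$. A quadratic variation built from $N$ modes can detect violations of size $N^{-1/2}$.

Section 2 states the results. Section 3 reduces them to a series of lemmas, which are proved in Section 4 and the Appendix. We write $\langle f,g\rangle=\int_{\mathbb T}fg$ and $e_k(x)=e^{2\pi ikx}$. The distance from $x\in\mathbb T$ to $0$ is $|x|$, and $\|\cdot\|_m$ is the norm of $L^m(\Omega)$. The symbol $\lesssim$ denotes inequality up to a constant.

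## 2 Set-up and main results

If $\alpha=1$, let $q$ be the Dirac mass at $0$. If $\alpha\in(0,1)$, let $q$ be an even function on $\mathbb T$ with Fourier coefficients $\hat q_k$ such that
$$0\le q(x)\lesssim|x|^{-\alpha},\qquad \hat q_k>0,\qquad \lim_{|k|\to\infty}|k|^{1-\alpha}\hat q_k\in(0,\infty).$$
An example is $q(x)=|\sin\pi x|^{-\alpha}$. Put $Qf:=q*f$, and let $\mathcal H$ be the completion of $C^\infty(\mathbb T)$ for $\|f\|_{\mathcal H}^2:=\langle f,Qf\rangle$. The noise $W$ is a cylindrical Wiener process on $\mathcal H$. Thus $\int\langle Y_s,dW_s\rangle$ has quadratic variation $\int\|Y_s\|^2_{\mathcal H}\,ds$.

Let $P_t=e^{t\partial_x^2/2}$, with kernel $p_t$. Solutions of (1.1) are continuous mild solutions [3]:
$$u_t(x)=P_tu_0(x)+\int_0^tP_{t-s}b(u_s)(x)\,ds+\int_0^t\langle p_{t-s}(x-\cdot)\sigma(u_s),dW_s\rangle .$$
Let $\hat{\mathcal G}_t$ be the completed $\sigma$-field generated by $(\hat u_s)_{s\le t}$. A *backward (semi)martingale* is a (semi)martingale for the right-continuous version of $(\hat{\mathcal G}_t)$. Quadratic variations are limits in probability along deterministic partitions with vanishing mesh.

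Fix $\varphi\in C^\infty(\mathbb T)$. For $\delta>0$ and $v\in C(\mathbb T)$, the *regularized KPZ term* is
$$k_\delta(v):=\Big\langle\varphi\,\frac{\sigma'}{\sigma}(P_\delta v),\ (\partial_xP_\delta v)^2-C_\delta(v)\Big\rangle,\qquad C_\delta(v)(x):=\|p_\delta(x-\cdot)\sigma(v)\|_{\mathcal H}^2 .$$

**Theorem 2.1 (The reversed equation).** *Let $\alpha\in(0,1]$ and assume:*

- **H1.** *$\sigma\in C_b^3(\mathbb R)$ and $\inf\sigma>0$.*
- **H2.** *$b\in C_b^2(\mathbb R)$.*

*Then $\hat K_t:=\lim_{\delta\to0}\int_0^tk_\delta(\hat u_s)\,ds$ exists in $L^2$ for $t<T$, and*
$$\langle\hat u_t,\varphi\rangle=\langle\hat u_0,\varphi\rangle-\hat K_t+\hat M_t+R_t,\qquad t\in[0,T). \tag{2.1}$$
*Here $\hat M$ is a continuous backward martingale with $[\hat M]_t=\int_0^t\|\sigma(\hat u_s)\varphi\|_{\mathcal H}^2\,ds$. The processes $\hat K$ and $R$ are continuous, adapted and of zero quadratic variation. Moreover, on every interval $[0,T']$ with $T'<T$:*

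1. *If $\alpha<1$, then $R_t=\int_0^t\beta_s\,ds$, where $\beta_s$ is a measurable function of $\hat u_s$ and $\|\beta_s\|_2\lesssim1$.*
2. *If $\alpha=1$, then $\|R_t-R_s\|_2\lesssim|t-s|^{1-\eta}$ for every $\eta>0$.*
3. *If $\alpha<\frac12$, then $\hat K$ is absolutely continuous.*

The next result allows $\sigma$ to vanish and does not require uniqueness for (1.1). Put $a:=\sigma^2$.

**Theorem 2.2 (The obstruction).** *Let $\alpha\in[\frac12,1]$. Let $u$ solve (1.1) on some stochastic basis, take values in a closed interval $I$, and satisfy $\sup_{t,x}\|u_t(x)\|_m<\infty$ for all $m$. Assume:*

- **H3.** *On $I$, we have $\sigma\ge0$, and $b$ is continuous with polynomial growth.*
- **H4.** *On $I$, the function $\sigma$ (if $\alpha<1$) or $a$ (if $\alpha=1$) is $C^2$, with derivatives of polynomial growth.*

*Let $0<t_1<t_2\le T$. If $\langle\hat u,\varphi\rangle$ is a backward semimartingale on $[T-t_2,T-t_1]$, then almost surely*
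$$\varphi(x)\,(aa')(u_t(x))=0\qquad\text{for all }t\in[t_1,t_2]\text{ and all }x. \tag{2.2}$$
*For $\alpha=1$, the same holds with $\mathbb T$ replaced by $\mathbb R$ and $\varphi\in C_c^\infty(\mathbb R)$.*

**Corollary 2.3 (Sharp threshold).** *Assume H1 and H2, with $\sigma$ nonconstant and $\varphi\not\equiv0$. On any nondegenerate compact subinterval of $[0,T)$, the process $\langle\hat u,\varphi\rangle$ is a backward semimartingale if and only if $\alpha<\frac12$.*

*Remark 2.4.*

1. The condition $\alpha<\frac12$ says that $Q$ is Hilbert–Schmidt on $L^2(\mathbb T)$.
2. Take $b=0$, $u_0\ge0$ and $u_0\not\equiv0$. For super-Brownian motion ($\alpha=1$, $a(v)=v$) and the parabolic Anderson model ($\alpha\ge\frac12$, $\sigma(v)=v$), condition (2.2) fails for every $\varphi\not\equiv0$, because $\mathbb E\,u_t=P_tu_0>0$. Their reversals therefore solve no Itô equation with a drift of finite variation. Theorem 2.2 also covers the Wright–Fisher coefficient $a(v)=v(1-v)$.
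3. For $\alpha=1$, we do not prove that $R$ is absolutely continuous. We do show, in Remark 4.1, that $\hat K$ is strictly rougher than $R$ when $\sigma$ is nonconstant and $\varphi\not\equiv0$.

## 3 Overview of the proofs

Set
$$\theta:=\tfrac12-\tfrac\alpha4,\qquad\kappa:=\tfrac{1-\alpha}4,\qquad g:=2\theta-\kappa=\tfrac{3-\alpha}4 .$$
Let $\eta:=0$ if $\alpha<1$, and let $\eta\in(0,\frac14)$ be arbitrary if $\alpha=1$. In both cases $\kappa+\eta>0$.

Fix $t_0\in(0,T\wedge1)$ and put $h:=t_0/2$. Time points lie in $[h,T]$ and $\delta\in(0,1]$. Constants may depend on $t_0,T,\eta,\varphi$ and the data of (1.1). We abbreviate
$$\sigma_t:=\sigma(u_t),\qquad u^\delta_t:=P_\delta u_t,\qquad\Lambda_\tau:=-\partial_x^2P_\tau,\qquad M_t:=\int_0^t\langle\sigma_s\varphi,dW_s\rangle,$$
and we identify convolution operators with their kernels.

Sections 3.1 and 3.2 assume H1 and H2. Let $D$ be the Malliavin derivative, with values in $\mathfrak h:=L^2([0,T];\mathcal H)$. Let $D^*$ be the Skorokhod integral and $\|\cdot\|_{1,m}$ the norm of $\mathbb D^{1,m}$. We use the following rules [23, Section 1.3]:
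$$\mathbb E[FD^*Y]=\mathbb E\langle DF,Y\rangle_{\mathfrak h},\qquad D^*(FY)=FD^*Y-\langle DF,Y\rangle_{\mathfrak h},\qquad\|D^*Y\|_2\le\|Y\|_{\mathbb D^{1,2}(\mathfrak h)}. \tag{3.1}$$

We write $Z=O(c)$ if $\|Z\|_{1,m}\le C_mc$ for every $m\ge2$, and $Z=O_0(c)$ if $\|Z\|_m\le C_mc$ for every $m\ge2$. For random fields, these bounds are uniform in $x$. A random field $\zeta$ on $\mathbb T$, not necessarily adapted, is *regular* if
$$\zeta=O(1)\qquad\text{and}\qquad\zeta(x)-\zeta(y)=O(|x-y|^{2\theta}).$$
For families of fields, the constants are required to be uniform.

### 3.1 The KPZ term as a Skorokhod integral

The KPZ term can be constructed from Itô's formula, as Zambotti [27] did for additive noise.

**Lemma 3.1.** *There is a continuous process $K$ on $[t_0,T]$ such that*
$$K_t-K_s=\int_s^tk_\delta(u_r)\,dr+O_0\big(\delta^{2\theta}+\delta^\theta(t-s)^{1/2}\big).$$

For $r\in[t_0,T]$, define
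$$\Theta:=\varphi\log\sigma(u_r^\delta),\qquad\Psi:=\varphi\,\sigma(u_r^\delta),\qquad Y^{r,\delta}_{r-\tau}:=\sigma_{r-\tau}\,\Lambda_{\delta+\tau}\Theta\quad(0\le\tau\le h),$$
and set $Y^{r,\delta}_s:=0$ for $s\notin[r-h,r]$. This anticipating process has two useful descriptions. Let $\ell_\delta:=1$ if $\alpha<1$ and $\ell_\delta:=\log(2/\delta)$ if $\alpha=1$.

**Lemma 3.2.** *For $0\le\tau\le h$, we have $Y^{r,\delta}_{r-\tau}=\Lambda_{\delta+\tau}\Psi+O((\delta+\tau)^{2\theta-1})$.*

**Lemma 3.3.** *We have $D^*Y^{r,\delta}=k_\delta(u_r)+O_0(\ell_\delta)$.*

Together, these lemmas control the size of $K$.

**Lemma 3.4.** *We have $\|K_t-K_s\|_2\lesssim|t-s|^{2/3}$. If $\alpha<\frac12$, then $\|K_t-K_s\|_2\lesssim|t-s|$.*

### 3.2 An integration by parts formula

Our goal is to show that $M-K$ is nearly a martingale in reversed time. Fix $t\in(t_0,T]$ and a test variable
$$F=f(\langle u_t,\varphi_1\rangle,\dots,\langle u_t,\varphi_n\rangle),\qquad f\in C_b^\infty,\quad\varphi_i\in C^\infty(\mathbb T),\quad\|F\|_2\le1 .$$
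No constant below depends on $F$ or $t$.

Let $J$ be the fundamental solution of the linearized equation:
$$\begin{aligned}J_{s,r}(x,y)=p_{r-s}(x-y)&+\int_s^r\langle p_{r-v}(x-\cdot),b'(u_v)J_{s,v}(\cdot,y)\rangle\,dv\\&+\int_s^r\langle p_{r-v}(x-\cdot)\sigma'(u_v)J_{s,v}(\cdot,y),dW_v\rangle .\end{aligned} \tag{3.2}$$
Uniqueness for this linear equation gives the flow property $J_{s,t}=J_{r,t}J_{s,r}$ and the standard formula $D_su_r(x)=J_{s,r}(x,\cdot)\sigma_s$; see [25]. We always use this version of the derivative. Define
$$U_{s,r}\zeta:=\sigma_r^{-1}J_{s,r}(\sigma_s\zeta),\qquad\lambda_s(\zeta):=\mathbb E\langle D_sF,\zeta\rangle .$$
By the flow property and (3.1), for $s<r<t$,
$$\lambda_s(\zeta)=\lambda_r(U_{s,r}\zeta),\qquad\mathbb E[FD^*Y]=\int_0^t\lambda_v(QY_v)\,dv. \tag{3.3}$$

The first estimate is an anticipating version of the Bismut–Elworthy–Li bound [7].

**Lemma 3.5.** *If $\zeta=O(1)$, then $|\lambda_s(\zeta)|\lesssim(t-s)^{-g}$.*

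The kernel $J_{s,r}$ differs from the heat kernel by a relative error of order $(r-s)^\theta$. In $U_{s,r}$, acting on regular fields, this error cancels against that of $\sigma_s/\sigma_r$. What remains is of order $(r-s)^{2\theta}$. Since $2\theta\ge g$, it can be summed over scales.

**Lemma 3.6.** *If $\zeta$ is regular, $t_0\le r<t$ and $0<\tau\le h$, then*
$$|\lambda_{r-\tau}(\zeta)-\lambda_r(P_\tau\zeta)|\lesssim\tau^{\kappa+\eta}(t-r)^{-\eta}.$$

**Proposition 3.7.** *For $t_0\le r<t$,*
$$\big|\lambda_r(Q(\sigma_r\varphi))-\mathbb E[Fk_\delta(u_r)]\big|\lesssim(t-r)^{-\eta}+\ell_\delta+\delta^\theta(t-r)^{-g}.$$

### 3.3 A quadratic variation that detects the obstruction

We now work under the hypotheses of Theorem 2.2, with $t_0<t_1$. Regularity of fields is understood with $O_0$ in place of $O$. Put $V_t:=\langle u_t,\varphi\rangle$.

The following criterion rests on the classical fact that backward and forward integrals differ by a covariation [9].

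**Lemma 3.8.** *Suppose that $V_{T-\cdot}$ is a backward semimartingale on $[T-t_2,T-t_1]$. Let $S^n$ be continuous forward semimartingales such that $S^n_t$ is a function of $u_t$ and $d[S^n,V]_t=\Gamma_t^n\,dt$. If $S^n\to0$ and $\Gamma^n\to\Gamma$ in $L^1(\Omega\times[t_1,t_2])$, then $\Gamma=0$ almost everywhere.*

Let $\vartheta\not\equiv0$ be smooth, real and even, with support in $\{1<|\xi|<2\}$. For large $N$, let $L=L_N$ be the Fourier multiplier $\vartheta(k/N)$, and put
$$v_N:=\sum_k\frac{\vartheta(k/N)^2\,\hat q_k}{(2\pi k)^2}\asymp N^{-4\theta},\qquad w_N:=\sum_k\frac{\vartheta(k/N)^2\,\hat q_k^2}{(2\pi k)^2}\asymp N^{\alpha-1}v_N .$$
For a smooth function $\chi$, define
$$S_N(t):=w_N^{-1}\big\langle\chi,\ (Lu_t)^2-v_N\,a(P_{N^{-2}}u_t)\big\rangle .$$
Normalized Wick powers serve a similar purpose in proofs of singularity of measures, for example in [15].

By Itô's formula, $S_N$ is a continuous semimartingale with $d[S_N,V]_t=\Gamma_N(t)\,dt$, where
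$$\Gamma_N(t)=w_N^{-1}\big\langle\chi,\ 2Lu_t\,L\psi_t-v_N\,a'(P_{N^{-2}}u_t)\,P_{N^{-2}}\psi_t\big\rangle,\qquad\psi_t:=\sigma_tQ(\sigma_t\varphi).$$

We compare $u$ with the Gaussian field $X_t(x):=\int_0^t\langle p_{t-s}(x-\cdot),dW_s\rangle$ by a local linearization in the spirit of [11]. Let $\gamma:=1$ if $\alpha<1$ and $\gamma:=\frac12$ if $\alpha=1$. Put $\varepsilon_N:=N^{-3\gamma\theta/2}$.

**Lemma 3.9.** *Let $f$ be $C^2$ with derivatives of polynomial growth, and let $\phi$ be smooth. Uniformly in $t\in[t_1,t_2]$,*
$$L(\phi f(u_t))=\phi f'(u_t)\,\sigma_t\,LX_t+O_0(N^{-2\theta}\varepsilon_N).$$

At $\alpha=\frac12$, the fluctuations of $S_N$ are of order one, so we average over scales.

**Proposition 3.10.** *In $L^1(\Omega\times[t_1,t_2])$, as $n\to\infty$,*
$$\frac1n\sum_{i=n+1}^{2n}S_{2^i}(t)\to0,\qquad\frac1n\sum_{i=n+1}^{2n}\Gamma_{2^i}(t)\to\langle\chi\varphi,(aa')(u_t)\rangle .$$

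### 3.4 Completing the proofs

*Proof of Theorem 2.1.* Put $Z:=M-K$. Let $t_0\le s<t\le T$ with $t-s\le1$, and choose $\delta:=(t-s)^4$, so that $\delta^\theta\le t-s$. By (3.3),
$$\mathbb E[F(M_t-M_s)]=\int_s^t\lambda_r(Q(\sigma_r\varphi))\,dr .$$
Proposition 3.7 and Lemma 3.1 give $|\mathbb E[F(Z_t-Z_s)]|\lesssim(t-s)^{1-\eta}$. The test variables are dense in the unit ball of square-integrable functions of $u_t$. Hence
$$\big\|\mathbb E[Z_t-Z_s\mid u_t]\big\|_2\lesssim(t-s)^{1-\eta}. \tag{3.4}$$
For $t-s>1$ this bound is trivial.

The increment $Z_t-Z_s$ is a function of $(u_r)_{s\le r\le t}$, by Lemma 3.1 and the weak form of (1.1). By the Markov property, the conditioning in (3.4) may therefore be replaced by $\hat{\mathcal G}_{T-t}$.

On $[0,T-t_0]$, put $\hat Z_t:=Z_{T-t}-Z_T$ and $A_{s,t}:=\mathbb E[\hat Z_t-\hat Z_s\mid\hat{\mathcal G}_s]$. For $s\le r\le t$,
$$\|A_{s,t}\|_2\lesssim(t-s)^{1-\eta},\qquad\mathbb E[A_{s,t}-A_{s,r}-A_{r,t}\mid\hat{\mathcal G}_s]=0 .$$
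Since $1-\eta>\frac12$, Lê's stochastic sewing lemma [17, Theorem 2.1] gives an adapted process $R^0$ with $R^0_0=0$ and
$$\|R^0_t-R^0_s\|_2\lesssim(t-s)^{1-\eta},\qquad\mathbb E[R^0_t-R^0_s\mid\hat{\mathcal G}_s]=A_{s,t}.$$
By Kolmogorov's criterion, we may take $R^0$ continuous. Then $\hat M:=\hat Z-R^0$ is a continuous backward martingale, and (2.1) holds with
$$\hat K_t=K_T-K_{T-t},\qquad R_t=R^0_t-\int_0^t\Big(\tfrac12\langle\hat u_s,\varphi''\rangle+\langle b(\hat u_s),\varphi\rangle\Big)ds .$$

Both $R$ and $\hat K$ (by Lemma 3.4) are Hölder continuous in $L^2$ with exponent above $\frac12$, so they have zero quadratic variation. Thus $[\hat M]$ is the quadratic variation of $\langle\hat u,\varphi\rangle$, which gives the stated formula. A continuous martingale with zero quadratic variation is constant, so the decompositions for different $t_0$ agree. Assertion 2 is now also proved.

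If $\alpha<1$, then $R^0$ is a Lipschitz curve in the Hilbert space $L^2(\Omega)$. It is therefore the integral of its derivative $\beta^0$, which exists almost everywhere and is bounded in $L^2$. As a left derivative, $\beta_s^0$ is $\hat{\mathcal G}_s$-measurable. As a right derivative, it then equals $\lim_{\epsilon\downarrow0}A_{s,s+\epsilon}/\epsilon$, which is a function of $\hat u_s$. This proves assertion 1. For $\alpha<\frac12$, Lemma 3.4 shows that $\hat K$ is also a Lipschitz curve in $L^2(\Omega)$, which proves assertion 3. ∎

*Proof of Theorem 2.2.* Lemma 3.8 and Proposition 3.10 give $\langle\chi\varphi,(aa')(u_t)\rangle=0$ for almost every $(\omega,t)$. Let $\chi$ range over a countable dense set and use the continuity of $u$.

For $\alpha=1$ on $\mathbb R$, take $\chi$ with compact support and replace sums over $k$ by integrals. The proofs of Lemmas 3.8 and 3.9 and of the case $\alpha=1$ of Proposition 3.10 are otherwise unchanged. ∎

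*Proof of Corollary 2.3.* For $\alpha<\frac12$, apply Theorem 2.1. For $\alpha\ge\frac12$, the function $aa'$ is nonzero on a nonempty open set. The law of $u_t(x)$ has full support by Lemma A.3, so (2.2) fails. ∎

## 4 Details of the proofs

We estimate products of stochastic integrals factor by factor, as in the size estimates of Chong [2], but in the norms $\|\cdot\|_{1,m}$. We also use an observation made in [2] for power variations: first-order errors from freezing $\sigma(u)$ can cancel or average out because $\sigma(u)$ is a function of the solution.

Suppose that $Y$ is adapted and $\|Y_s(x)\|_{1,m}\le y_s(x)$. Apply the Burkholder and Minkowski inequalities to the stochastic integral and to its derivative $Y+\int\langle DY_s,dW_s\rangle$. Since $q\ge0$, this gives
$$\Big\|\int\langle Y_s,dW_s\rangle\Big\|_{1,m}^2\lesssim\int\|y_s\|_{\mathcal H}^2\,ds. \tag{4.1}$$
The same bound holds with $\|\cdot\|_m$ throughout.

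For bounded $\tau>0$, real $j\ge0$ and integers $n\ge0$, the heat kernel satisfies
$$c_\tau:=\|p_\tau\|_{\mathcal H}^2=\|Qp_{2\tau}\|_\infty\lesssim\tau^{-\alpha/2},\qquad|z|^j|\partial_z^np_\tau(z)|\lesssim\tau^{(j-n)/2}p_{2\tau}(z). \tag{4.2}$$
With (4.1), (4.2) and Gronwall's lemma, the usual moment and increment estimates read
$$u_t=O(1),\qquad u_t(x)-u_s(y)=O(|t-s|^\theta+|x-y|^{2\theta}). \tag{4.3}$$
Under the hypotheses of Theorem 2.2, they hold with $O_0$.

Regularity is preserved by products, by composition with functions having bounded first and second derivatives, and by the operators $Q$, $P_\tau$ and $\tau\Lambda_\tau$. If $\zeta$ is regular and $f\in C_b^3$, then
$$\begin{gathered}P_\tau\zeta-\zeta=O(\tau^\theta),\qquad\Lambda_\tau\zeta=O(\tau^{\theta-1}),\\ \Lambda_\tau(\varphi f(\zeta))=\varphi f'(\zeta)\Lambda_\tau\zeta+O(\tau^{2\theta-1}).\end{gathered} \tag{4.4}$$
For the last identity, Taylor's formula gives
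$$(\varphi f(\zeta))(x+z)=(\varphi f(\zeta))(x)+z\,(\varphi'f(\zeta))(x)+(\varphi f'(\zeta))(x)\big(\zeta(x+z)-\zeta(x)\big)+O(|z|^{4\theta}).$$
The kernel $\Lambda_\tau$ is even and has integral zero, so it removes the first two terms. The remainder is bounded by (4.2).

*Proof of Lemma 3.1.* Let $\Phi$ be an antiderivative of $\log\sigma$, so that $\Phi''=\sigma'/\sigma$. Apply Itô's formula to $\Phi(u_r^\delta(x))$ and integrate against $\varphi$. With $G^\delta_r:=P_\delta(\varphi\Phi'(u^\delta_r))$, we obtain
$$\begin{aligned}\frac12\int_s^tk_\delta(u_r)\,dr={}&\langle\Phi(u_s^\delta)-\Phi(u_t^\delta),\varphi\rangle+\int_s^t\langle\sigma_rG_r^\delta,dW_r\rangle\\&+\int_s^t\Big(\tfrac12\langle\Phi(u_r^\delta),\varphi''\rangle+\langle b(u_r),G_r^\delta\rangle\Big)dr .\end{aligned}$$
Define $\frac12(K_t-K_s)$ as the right-hand side with $\delta=0$. Setting $\delta=0$ changes the first term by $O_0(\delta^{2\theta})$, by Lemma A.2. It changes the integrands by $O_0(\delta^\theta)$. Now use (4.1). ∎

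*Proof of Lemma 3.2.* Put $\rho:=\delta+\tau$. By (4.4), up to errors $O(\rho^{2\theta-1})$,
$$\Lambda_\rho\Theta=\varphi\,\frac{\sigma'}{\sigma}(u_r^\delta)\,\Lambda_\rho u_r^\delta,\qquad\Lambda_\rho\Psi=\varphi\,\sigma'(u_r^\delta)\,\Lambda_\rho u_r^\delta .$$
The claim follows because $\sigma_{r-\tau}=\sigma(u_r^\delta)+O(\rho^\theta)$ and $\Lambda_\rho u_r^\delta=O(\rho^{\theta-1})$. ∎

*Proof of Lemma 3.3.* Write $s=r-\tau$ and $\rho=\delta+\tau$. We have $Y^{r,\delta}=\int\Theta(x)Y^x\,dx$, where
$$Y^x_s:=\sigma_s\Lambda_\rho(x-\cdot)\,\mathbf 1_{[r-h,r]}(s)$$
is adapted. By (3.1),
$$D^*Y^{r,\delta}=\langle\Theta,\mathcal I\rangle-\int_0^h\mathcal T_\tau\,d\tau, \tag{4.5}$$
where $\mathcal I(x):=\int\langle Y^x_s,dW_s\rangle$ and
$$\mathcal T_\tau:=\iint\varphi(x)\Phi''(u_r^\delta(x))\,(P_\delta J_{s,r})(x,y)\,w(x,y)\,dx\,dy,\qquad w(x,\cdot):=\sigma_sQ\big(\sigma_s\Lambda_\rho(x-\cdot)\big).$$

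The mild equation and (4.4) give
$$\mathcal I=\Lambda_\delta u_r-\Lambda_{\delta+h}u_{r-h}-\int_0^h\Lambda_\rho b(u_s)\,d\tau=\Lambda_\delta u_r+O_0(1).$$
Integrating by parts in $x$, and noting that $\langle\varphi'',\Phi(u_r^\delta)\rangle=O_0(1)$, we get
$$\langle\Theta,\mathcal I\rangle=\langle\varphi\Phi''(u_r^\delta),(\partial_xu_r^\delta)^2\rangle+O_0(1). \tag{4.6}$$

Split $\mathcal T_\tau=\mathcal T^1_\tau+\mathcal T^2_\tau$ according to $P_\delta J_{s,r}=p_\rho+P_\delta(J_{s,r}-p_\tau)$. For the first part, set
$$\begin{aligned}B_\tau(z_1,z_2)&:=\int\varphi(x)\Phi''(u_r^\delta(x))\,\sigma_s(x+z_1)\,\sigma_s(x+z_2)\,dx,\\ B&:=\langle\varphi,(\sigma\sigma')(u_r)\rangle .\end{aligned}$$
We claim that
$$B_\tau(z_1,z_2)=B+O_0(\rho^{1/2}+|z_1|+|z_2|). \tag{4.7}$$
Let $G(v_0,v_1,v_2):=\Phi''(v_0)\sigma(v_1)\sigma(v_2)$, and choose $H_i$ with $H_i'(v)=\partial_iG(v,v,v)$. Taylor's formula gives
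$$\Big|G(v_0,v_1,v_2)-G(v,v,v)-\sum_{i=0}^2\big(H_i(v_i)-H_i(v)\big)\Big|\lesssim\sum_{i=0}^2|v_i-v|^2 .$$
Apply this with $v=u_r(x)$ and integrate against $\varphi$. Lemma A.2 bounds the terms containing $H_i$. The quadratic remainder is bounded by (4.3), since $2\theta\ge\frac12$. This proves (4.7).

Now $\mathcal T^1_\tau$ is the integral of $B_\tau$ against the signed measure $p_\rho(z_1)q(z_1-z_2)\Lambda_\rho(z_2)\,dz_1dz_2$. Its total mass is $\langle p_\rho,Q\Lambda_\rho\rangle=-\partial_\rho c_\rho$. By (4.2) and (4.7),
$$\mathcal T^1_\tau=-B\,\partial_\rho c_\rho+O_0(\rho^{-(1+\alpha)/2}). \tag{4.8}$$
The same argument with $\tau=0$ and the measure $p_\delta(z_1)q(z_1-z_2)p_\delta(z_2)\,dz_1dz_2$ gives
$$\langle\varphi\Phi''(u_r^\delta),C_\delta(u_r)\rangle=c_\delta B+O_0(1). \tag{4.9}$$

For $\mathcal T^2_\tau$, note that $|w|\lesssim\rho^{-1-\alpha/2}$ by (4.2). Replace $\Phi''(u_r^\delta(x))$ by $\Phi''(u_s(x))$. By Lemma A.1(a), the error is $O_0(\rho^{2\theta-1-\alpha/2})=O_0(\rho^{-\alpha})$.

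The new weight $\tilde w(x,y):=\varphi(x)\Phi''(u_s(x))w(x,y)$ is a function of $u_s$, so it can be moved inside the integrals in (3.2). The remaining expression equals
$$\int_s^r\langle b'(u_v),E_v\rangle\,dv+\int_s^r\langle\sigma'(u_v)E_v,dW_v\rangle,$$
where
$$E_v(z):=\iint\tilde w(x,y)\,p_{\delta+r-v}(x-z)\,J_{s,v}(z,y)\,dx\,dy=O_0(\rho^{-1-\alpha/2}).$$
By (4.1), this expression is $O_0(\tau^{1/2}\rho^{-1-\alpha/2})$. Hence $\mathcal T^2_\tau=O_0(\rho^{-(1+\alpha)/2})$.

Since $\int_0^h\rho^{-(1+\alpha)/2}d\tau\lesssim\ell_\delta$, it follows from (4.8) that
$$\int_0^h\mathcal T_\tau\,d\tau=(c_\delta-c_{\delta+h})B+O_0(\ell_\delta).$$
Combine this with (4.5), (4.6) and (4.9), and use $c_{\delta+h}\lesssim1$. ∎

*Proof of Lemma 3.4.* For a regular field $\zeta$, Parseval's identity applied to $\zeta(\cdot+\frac1{4n})-\zeta$ gives
$$\sum_{n\le|k|<2n}\|\hat\zeta_k\|_{1,2}^2\lesssim n^{-4\theta}. \tag{4.10}$$
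Summing over dyadic $n$, we find
$$\|\Lambda_\rho\Psi\|^2_{\mathbb D^{1,2}(\mathcal H)}\lesssim\sum_{n}n^{\alpha-1}\,n^4e^{-\rho n^2}\,n^{-4\theta}\lesssim\rho^{-\alpha-1/2}.$$
The error in Lemma 3.2 has squared norm $\lesssim\rho^{-\alpha}$. Thus (3.1) and Lemma 3.3 yield
$$\|k_\delta(u_r)\|_2^2\lesssim\ell_\delta^2+\int_\delta^{\delta+h}\rho^{-\alpha-1/2}\,d\rho .$$

If $\alpha<\frac12$, the right-hand side is bounded, and we let $\delta\to0$ in Lemma 3.1. For every $\alpha$ it is $\lesssim\delta^{-1/2}$. With $\epsilon=|t-s|\le1$, Lemma 3.1 then gives
$$\|K_t-K_s\|_2\lesssim\epsilon\delta^{-1/4}+\delta^{1/2}+\delta^{1/4}\epsilon^{1/2}.$$
Choose $\delta=\epsilon^{4/3}$. ∎

*Proof of Lemma 3.5.* Put
$$Y_r:=(t-s)^{-1}\,\mathbf 1_{(s,t)}(r)\,Q^{-1}U_{s,r}\zeta .$$
We bound its norm in $\mathbb D^{1,2}(\mathfrak h)$. Write $\tau=r-s$ and $\xi=U_{s,r}\zeta$. By Lemma A.1(a), $\xi=O(1)$.

If $\alpha<1$, then $\|Q^{-1}\xi\|_{\mathcal H}$ is equivalent to the Sobolev norm of $\xi$ of order $\frac{1-\alpha}2$. Therefore
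$$\|Q^{-1}\xi\|_{\mathcal H}^2\lesssim\|\xi\|_{L^2(\mathbb T)}^2+\iint\frac{|\xi(x)-\xi(x')|^2}{|x-x'|^{2-\alpha}}\,dx\,dx',$$
and likewise for $D\xi$. Lemma A.1(b) and (4.3) give $\xi(x)-\xi(x')=O(|x-x'|^{1/2}\tau^{-1/4})$. Hence
$$\|Q^{-1}\xi\|^2_{\mathbb D^{1,2}(\mathcal H)}\lesssim1+\int_0^\infty\Big(1\wedge\frac z{\sqrt\tau}\Big)z^{\alpha-2}\,dz\lesssim\tau^{-(1-\alpha)/2}.$$
If $\alpha=1$, the final bound is immediate, since $Q$ is the identity.

Integration in $r$ gives $\|Y\|_{\mathbb D^{1,2}(\mathfrak h)}\lesssim(t-s)^{-g}$. By (3.3), $\lambda_s(\zeta)=\mathbb E[FD^*Y]$, and (3.1) finishes the proof. ∎

*Proof of Lemma 3.6.* Put $s_j:=r-2^{-j}\tau$, $\epsilon_j:=2^{-j-1}\tau$ and $\zeta_j:=P_{s_j-s_0}\zeta$. The fields $\zeta_j$ are uniformly regular. By (3.3), Lemma A.1(c) and Lemma 3.5,
$$\begin{aligned}|\lambda_{s_j}(\zeta_j)-\lambda_{s_{j+1}}(\zeta_{j+1})|&=\big|\lambda_{s_{j+1}}\big((U_{s_j,s_{j+1}}-P_{\epsilon_j})\zeta_j\big)\big|\\&\lesssim\epsilon_j^{2\theta}(t-r+\epsilon_j)^{-g}\le\epsilon_j^{\kappa+\eta}(t-r)^{-\eta}.\end{aligned}$$
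In the same way, $|\lambda_{s_j}(\zeta_j)-\lambda_r(P_\tau\zeta)|\lesssim\epsilon_j^{2\theta}(t-r)^{-g}\to0$. Sum over $j\ge0$. ∎

*Proof of Proposition 3.7.* Since $\sigma_r\varphi-P_\delta\Psi=O(\delta^\theta)$, Lemma 3.5 allows us to replace $\lambda_r(Q(\sigma_r\varphi))$ by $\lambda_r(QP_\delta\Psi)$. The error is $\lesssim\delta^\theta(t-r)^{-g}$. Next, write
$$P_\delta\Psi=P_hP_{\delta+h}\Psi+\int_0^hP_\tau\Lambda_{\delta+\tau}\Psi\,d\tau .$$
For the first term, Lemmas 3.6 and 3.5 give
$$|\lambda_r(P_hQP_{\delta+h}\Psi)|\lesssim(t-r)^{-\eta}+|\lambda_{r-h}(QP_{\delta+h}\Psi)|\lesssim(t-r)^{-\eta}.$$

For the integral, apply Lemma 3.6 to the regular field $(\delta+\tau)Q\Lambda_{\delta+\tau}\Psi$. Then apply Lemmas 3.2 and 3.5. This gives
$$\begin{aligned}\big|\lambda_r(P_\tau Q\Lambda_{\delta+\tau}\Psi)-\lambda_{r-\tau}(QY^{r,\delta}_{r-\tau})\big|&\lesssim\tau^{\kappa+\eta-1}(t-r)^{-\eta}+\tau^{2\theta-1}(t-r+\tau)^{-g}\\&\lesssim\tau^{\kappa+\eta-1}(t-r)^{-\eta}.\end{aligned}$$
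The bound is integrable in $\tau$ because $\kappa+\eta>0$. Finally, by (3.3),
$$\int_0^h\lambda_{r-\tau}(QY^{r,\delta}_{r-\tau})\,d\tau=\mathbb E[FD^*Y^{r,\delta}],$$
and Lemma 3.3 applies. ∎

*Proof of Lemma 3.8.* Choose $\epsilon_n\to0$ such that $S^n/\epsilon_n\to0$ in measure, and put $H^n:=\epsilon_n\sin(S^n/\epsilon_n)$. This process is continuous and adapted in both time directions.

Along partitions of $[s,t]\subset[t_1,t_2]$, consider the sums
$$\sum_iH^n_{r_i}(V_{r_{i+1}}-V_{r_i})\qquad\text{and}\qquad\sum_iH^n_{r_{i+1}}(V_{r_{i+1}}-V_{r_i}).$$
The first converges to an Itô integral against $V$. The second converges to an Itô integral against the backward semimartingale $-V_{T-\cdot}$. Since $|H^n|\le\epsilon_n$, both integrals tend to $0$ in probability as $n\to\infty$. Their difference is
$$[H^n,V]_t-[H^n,V]_s=\int_s^t\cos(S^n_r/\epsilon_n)\,\Gamma^n_r\,dr,$$
which converges to $\int_s^t\Gamma_r\,dr$. This integral therefore vanishes almost surely for all $s<t$. ∎

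*Proof of Lemma 3.9.* The kernel of $L$ is even and has integral zero. For every $j$ and $r\ge0$, the kernel of $LP_r$ is bounded by
$$C_j(1+N^2r)^{-j}\,N(1+N|z|)^{-4}. \tag{4.11}$$
The Taylor expansion used for (4.4) gives $L(\phi f(u_t))=\phi f'(u_t)Lu_t+O_0(N^{-4\theta})$. Since $N^{-2\theta}\le\varepsilon_N$, it remains to treat $Lu_t$.

Put $\tau:=N^{-3/2}$ and $s:=t-\tau$, so that $\varepsilon_N=\tau^{\gamma\theta}$. Restart the mild equations at time $s$. By (4.11), the terms $LP_\tau u_s$ and $LP_\tau X_s$ and the contribution of $b$ are $O_0(N^{-2})$. Up to these terms,
$$Lu_t(x)-\sigma_s(x)LX_t(x)=\int_s^t\big\langle(LP_{t-r})(x-\cdot)\,(\sigma_r-\sigma_s(x)),dW_r\big\rangle .$$
By H4 and (4.3),
$$\sigma_r(y)-\sigma_s(x)=O_0\big(\varepsilon_N(1+N|x-y|)\big).$$
For $\alpha=1$, this uses $|\sigma(v)-\sigma(v')|\le|a(v)-a(v')|^{1/2}$.

Since $\|N(1+N|\cdot|)^{-3}\|_{\mathcal H}^2\lesssim N^\alpha$, estimates (4.1) and (4.11) show that the integral is $O_0(N^{\alpha/2-1}\varepsilon_N)=O_0(N^{-2\theta}\varepsilon_N)$. Replacing $\sigma_s(x)$ by $\sigma_t(x)$ costs the same amount, because $LX_t=O_0(N^{-2\theta})$. ∎

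*Proof of Proposition 3.10.* All bounds are uniform in $t\in[t_1,t_2]$, and we omit $t$. The Fourier coefficients of $LX$ are centered Gaussian and independent up to conjugation. Their variances are
$$m_k=\frac{\vartheta(k/N)^2\,\hat q_k\,(1-e^{-4\pi^2k^2t})}{(2\pi k)^2}\lesssim N^{\alpha-3}\,\mathbf 1_{N<|k|<2N}.$$
Put $\Xi_N:=w_N^{-1}((LX)^2-v_N)$. Its mean is exponentially small. We repeatedly use that all $L^m$ norms are equivalent on Gaussian polynomials of degree two.

By Lemma 3.9,
$$S_N=\langle\chi a(u),\Xi_N\rangle+O_0(N^{1-\alpha}\varepsilon_N). \tag{4.12}$$
The error tends to zero. This is clear for $\alpha=1$. For $\alpha\in[\frac12,1)$, it follows from $\frac{3\theta}2-(1-\alpha)=\frac{5\alpha-2}8>0$.

*The case $\alpha=1$.* Here $\psi=\varphi a(u)$ and $v_N=w_N$. Lemma 3.9 gives
$$\Gamma_N=\langle\chi\varphi(aa')(u),1+2\Xi_N\rangle+O_0(\varepsilon_N).$$
For an interval $\Delta$, the Wick and Parseval formulas give
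$$\operatorname{Var}\int_\Delta\Xi_N\le2|\Delta|\,v_N^{-2}\sum_km_k^2\lesssim|\Delta|/N .$$
Approximate a regular field $A$ by a step function on intervals of length about $N^{-1/2}$. The approximation error is $O_0(N^{-1/4})$, and each interval contributes $O_0(N^{-3/4})$. Hence $\langle A,\Xi_N\rangle=O_0(N^{-1/4})$, and
$$S_N=O_0(N^{-3/16}),\qquad\Gamma_N=\langle\chi\varphi,(aa')(u)\rangle+O_0(N^{-3/16}). \tag{4.13}$$

*The case $\frac12\le\alpha<1$.* Write $\sigma,\sigma'$ for $\sigma(u),\sigma'(u)$, and put $\zeta:=Q(\sigma\varphi)$. Since $\sigma$ and $\zeta$ are regular,
$$L\psi=\zeta\,L\sigma+\sigma\,QL(\sigma\varphi)+O_0(N^{-4\theta}).$$
Also $a'(u)\psi=2\sigma^2\sigma'\zeta$. Lemma 3.9 therefore yields
$$\Gamma_N=\langle2\chi\sigma^2\sigma'\zeta,\Xi_N\rangle+2w_N^{-1}\big\langle\chi\sigma^2LX,\ Q(\varphi\sigma\sigma'LX)\big\rangle+O_0(N^{1-\alpha}\varepsilon_N). \tag{4.14}$$

The weights in (4.12) and (4.14) are regular fields that depend on $X$. We separate them from $X$ by expanding them in Fourier series. Let $A$ be regular. Since $2\theta>\frac12$, the $L^2$ version of (4.10) gives $\sum_j\|\hat A_j\|_2^{1-\epsilon}<\infty$ for small $\epsilon>0$. Interpolating with $\|\hat A_j\|_4\lesssim1$, we get
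$$\sum_j\|\hat A_j\|_m\lesssim1\qquad\text{for some }m>2. \tag{4.15}$$

Uniformly in $j$,
$$\operatorname{Var}\langle e_j,\Xi_N\rangle\le2w_N^{-2}\sum_km_km_{k+j}\lesssim N^{1-2\alpha}\le1 .$$
The fields $\Xi_{2^i}$ involve disjoint sets of frequencies, so they are independent. By (4.15) and the Cauchy–Schwarz inequality,
$$\Big\|\frac1n\sum_{i=n+1}^{2n}\langle A,\Xi_{2^i}\rangle\Big\|_1\lesssim n^{-1/2}.$$
This deals with (4.12) and with the first term in (4.14).

For the second term, put $G^N_{ij}:=w_N^{-1}\langle e_iLX,Q(e_jLX)\rangle$. Uniformly in $j$,
$$\mathbb E\|e_jLX\|_{\mathcal H}^2=\sum_k\hat q_{k+j}\,m_k\lesssim N^\alpha N^{\alpha-3}\asymp w_N .$$
Hence $G^N_{ij}=O_0(1)$ uniformly in $i,j,N$. For fixed $i,j$, the variance of $G^N_{ij}$ is $\lesssim N^{-1}$. Since $\hat q_{k+j}/\hat q_k\to1$ as $|k|\to\infty$,
$$\mathbb E\,G^N_{ij}=\mathbf 1_{i+j=0}\;w_N^{-1}\sum_k\hat q_{k+j}\,m_k\longrightarrow\mathbf 1_{i+j=0}.$$
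For regular $A$ and $A'$, estimate (4.15), Hölder's inequality and dominated convergence now give
$$w_N^{-1}\langle A\,LX,Q(A'LX)\rangle=\sum_{i,j}\hat A_i\hat A'_j\,G^N_{ij}\longrightarrow\langle A,A'\rangle\qquad\text{in }L^1(\Omega).$$
The second term in (4.14) thus converges to $\langle\chi\varphi,2\sigma^3\sigma'\rangle=\langle\chi\varphi,(aa')(u)\rangle$. Dominated convergence in $t$ completes the proof. ∎

*Remark 4.1.* In the setting of Corollary 2.3 with $\alpha=1$, the process $\hat K$ does not satisfy assertion 2 of Theorem 2.1. To see this, note that $S_N(t)-S_N(s)=O_0(N|t-s|^{1/4})$ by (4.3). Interpolating with (4.13), we get $S_N\to0$ in $C^\epsilon([t_1,t_2];L^2)$ for some $\epsilon>0$.

Suppose that $\hat K$ were Hölder continuous in $L^2$ with exponent above $1-\epsilon$. Young's estimate would then show that the integral of $S_N(T-\cdot)$ against $R-\hat K$ tends to zero in $L^1$. The corresponding Itô integrals against $\hat M$ and $V$ also tend to zero. As in Lemma 3.8, this would give $\int_s^t\Gamma_N\to0$ on all subintervals of $[t_1,t_2]$, contradicting (4.13) and Lemma A.3.

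## A Auxiliary results

We assume H1 and H2 throughout this appendix.

**Lemma A.1.** *Let $h\le s<r\le T$ and $\tau=r-s$.*

(a) *We have $J_{s,r}(x,y)=p_\tau(x-y)\,(1+O(\tau^\theta))$.*

(b) *If $\alpha<1$, then*
$$J_{s,r}(x,y)-J_{s,r}(x',y)=O\Big(|x-x'|^{1/2}\tau^{-1/4}\big[p_{2\tau}(x-y)+p_{2\tau}(x'-y)\big]\Big).$$

(c) *If $\zeta$ is regular, then $U_{s,r}\zeta=P_\tau\zeta+O(\tau^{2\theta})$.*

*Proof.* The Brownian bridge density $p_v(x-\cdot)p_{v'}(\cdot-y)/p_{v+v'}(x-y)$ is a mixture of translates of $p_{vv'/(v+v')}$. By (4.2),
$$\|p_v(x-\cdot)\,p_{v'}(\cdot-y)\|_{\mathcal H}^2\lesssim\big(v^{-\alpha/2}+v'^{-\alpha/2}\big)\,p_{v+v'}(x-y)^2. \tag{A.1}$$

(a) Put $n(r):=\sup_{x,y}\|J_{s,r}(x,y)\|_m^2/p_{r-s}(x-y)^2$. From (3.2) and (A.1),
$$n(r)\lesssim1+\int_s^r\big((r-v)^{-\alpha/2}+(v-s)^{-\alpha/2}\big)\,n(v)\,dv .$$
The same recursion holds for the Picard iterates. Its kernel is bounded in $L^{3/2}(dv)$, so the Hölder and Gronwall inequalities give $n\lesssim1$.

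The argument also applies to $DJ$. Its additional source terms involve only $J$ and $J\,Du$, which are already controlled in every $L^m$. Hence $J_{s,r}(x,y)=O(p_\tau(x-y))$. Substituting this into (3.2) and using (4.1) and (A.1) proves (a).

(b) Insert the bound
$$|p_v(x-z)-p_v(x'-z)|\lesssim|x-x'|^{1/2}v^{-1/4}\big[p_{2v}(x-z)+p_{2v}(x'-z)\big]$$
into (3.2), and use (a), (4.1) and (A.1). The time integral that arises is $\int_0^\tau v^{-1/2}(v^{-\alpha/2}+(\tau-v)^{-\alpha/2})\,dv$, which is bounded because $\alpha<1$.

(c) By (a), (4.2) and (4.3), the kernel of $U_{s,r}-P_\tau$ is $O(\tau^\theta p_{2\tau}(x-y))$. Its integral against $\zeta(y)-\zeta(x)$ is therefore $O(\tau^{2\theta})$. It remains to prove that $U_{s,r}1=1+O(\tau^{2\theta})$.

Put $\xi_v:=J_{s,v}\sigma_s$ for $v\in(s,r]$. By (a) and (4.3), $\xi_v=\sigma_v+O(\tau^\theta)$. Consequently,
$$\begin{aligned}\sigma'(u_v(z))\,\xi_v(z)&=\sigma'(u_s(x))\,\sigma_v(z)+O(\tau^\theta+|x-z|^{2\theta}),\\P_\tau\sigma_s(x)&=\sigma_s(x)+\sigma'(u_s(x))\,(P_\tau u_s-u_s)(x)+O(\tau^{2\theta}).\end{aligned}$$
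Insert these expansions into the equation for $\xi_r$ obtained from (3.2), and compare with the mild equation for $u_r$ restarted at time $s$. Both drift integrals are $O(\tau)$. By (4.1),
$$\xi_r(x)=\sigma_s(x)+\sigma'(u_s(x))\big(u_r(x)-u_s(x)\big)+O(\tau^{2\theta})=\sigma_r(x)+O(\tau^{2\theta}).$$
Divide by $\sigma_r(x)$. ∎

**Lemma A.2.** *Let $H\in C^2(\mathbb R)$ have bounded first and second derivatives. For $h\le s\le r\le T$ with $r-s\le1$,*
$$\begin{aligned}\langle H(u_r^\delta)-H(u_r),\varphi\rangle&=O_0(\delta^{2\theta}),\\ \langle H(u_s(\cdot+z))-H(u_r),\varphi\rangle&=O_0\big((r-s)^{1/2}+|z|\big).\end{aligned}$$

*Proof.* Taylor expansion at $u_r^\delta(x)$ gives $P_\delta H(u_r)-H(u_r^\delta)=O_0(\delta^{2\theta})$. Also $\langle H(u_r),P_\delta\varphi-\varphi\rangle=O_0(\delta)$. This proves the first bound.

For the second, move the shift onto $\varphi$, at a cost of $O_0(|z|)$. Put $\tau=r-s$. By the first bound, we may replace $H(u_s)$ by $H(P_\tau u_s)$. Taylor's formula and the mild equation give
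$$\langle H(u_r)-H(P_\tau u_s),\varphi\rangle=\int_s^r\big\langle\sigma_vP_{r-v}\big(\varphi H'(P_\tau u_s)\big),dW_v\big\rangle+O_0(\tau^{2\theta}).$$
The integrand is bounded, so the integral is $O_0(\tau^{1/2})$. ∎

**Lemma A.3.** *For $t>0$ and $x\in\mathbb T$, the law of $u_t(x)$ has support $\mathbb R$.*

*Proof.* Let $\mathcal S$ be the support, and let $(\pi_c)_{c\in\mathbb R}$ be the flow of the ODE $\dot v=\sigma(v)$. Fix $c$. Let $\tilde u$ solve (1.1) with the additional drift $(c/\epsilon)\sigma(\tilde u)$ on $[t-\epsilon,t]$. Since $\hat q_0>0$, this is a Cameron–Martin shift of $W$. Hence $\tilde u_t(x)\in\mathcal S$ almost surely.

On $[t-\epsilon,t]$, the field $\pi_{c(s-t+\epsilon)/\epsilon}(u_{t-\epsilon})$ is regular. By (4.4), it satisfies the mild equation with the additional drift alone, up to an error $O_0(\epsilon^\theta)$. The contributions of $b$ and of the noise to $\tilde u$ on this interval are also $O_0(\epsilon^\theta)$. Gronwall's lemma gives
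$$\tilde u_t(x)=\pi_c(u_{t-\epsilon}(x))+O_0(\epsilon^\theta).$$
Letting $\epsilon\to0$, we obtain $\pi_c(u_t(x))\in\mathcal S$ almost surely. Thus $\mathcal S$ is invariant under the flow, which acts transitively on $\mathbb R$ by H1. ∎
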